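\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheoremstyle{colon}{\medskipamount}{\medskipamount}{}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1:}\ }{\ $\blacksquare$\par\medskip}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lie}{\operatorname{Lie}}
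\newcommand{\im}{\operatorname{im}}
\newcommand{\gs}{\mathfrak s}
\newcommand{\gsp}{\mathfrak{sp}}

\begin{document}

\begin{center}
{\LARGE\bf Orbits and rigidity for large automorphism\\[3mm]
groups of hyperk\"ahler manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\Gamma$ be a group of automorphisms of a hyperk\"ahler manifold $M$ containing two parabolic elements with different Lagrangian fibrations. Amerik and Verbitsky proved that $\Gamma$ is ergodic. We show that, unless the action comes from an abelian variety by the Kummer construction, every orbit outside a proper real algebraic subset is dense, and the volume is the only invariant probability measure on the complement of this subset. We also prove a Torelli theorem for these actions: a measurable isomorphism between two of them, matching a parabolic element with a parabolic element, is a birational map up to complex conjugation. Finally, we show that non-trivial ergodic joinings lie on subvarieties, and we compute the algebraic hull of the derivative in terms of the holonomy of a contraction of $M$.
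\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{K3 surfaces}

A parabolic automorphism of a K3 surface has a power which acts by translations along a pencil of curves of genus one. Cantat \cite{C} proved that two such automorphisms with different pencils generate an ergodic group. Almost every orbit is therefore dense, but this says nothing about the orbit of a given point.

Non-dense orbits do occur. There may be finite orbits, invariant curves, and invariant real loci. When $SL(2,\Z)$ acts on the Kummer surface of the square of an elliptic curve, the finite orbits are even dense.

These exceptions were studied by Cantat and Dujardin. In \cite{CD1} they classify the invariant measures. In \cite{CD2} they show, for actions defined over a number field, that the finite orbits are Zariski dense only in the Kummer case. Orbit closures are described in \cite{CD1,CD3} under restrictions on the invariant subvarieties.

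\subsection{Hyperk\"ahler manifolds}

Let $M$ be a hyperk\"ahler manifold of dimension $2n$. By this we always mean a simply connected compact K\"ahler manifold with $H^{2,0}(M)$ spanned by a symplectic form $\Omega$. We write $\mu$ for the probability measure proportional to $\Omega^n\wedge\overline\Omega{}^n$.

\begin{definition}
A subgroup $\Gamma\subset\Aut(M)$ is {\bf large} if it contains two parabolic automorphisms whose fixed isotropic classes in $H^{1,1}(M)$ are not proportional.
\end{definition}

Amerik and Verbitsky \cite{AV2} proved that a large group is ergodic on $(M,\mu)$. They assumed the hyperk\"ahler SYZ conjecture, which has since been proved \cite{EM,OAI}. They also asked whether the theory of Cantat and Dujardin extends to higher dimension. There one has to deal with possible invariant submanifolds of every intermediate dimension, real as well as complex. We prove that, apart from the Kummer case, a single proper real algebraic subset contains all of them.

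Let $V\subset H^{1,1}(M,\R)$ be the span of the isotropic classes of the parabolic elements of $\Gamma$. The curves orthogonal to $V$ are contracted by an equivariant birational morphism $M\to M_\Gamma$ (Subsection \ref{ss:contr}).

\begin{definition}
A large group $\Gamma$ is {\bf Kummer} if $M_\Gamma$ is the quotient of an abelian variety by a finite group acting freely in codimension one.
\end{definition}

If $\Gamma$ is not Kummer, the restricted holonomy group of a singular Ricci-flat metric on $M_\Gamma$ is
\[
\Sp(m)^r,\qquad mr=n
\]
(Proposition \ref{p:hol}). For example, $r=n$ for the action on $S^{[n]}$ induced by a large non-Kummer group on a K3 surface $S$.

When $V$ contains an ample class, we have $M_\Gamma=M$, so that $\Gamma$ is not Kummer and $r=1$. This holds if $\Gamma$ is a lattice in the orthogonal group of the N\'eron--Severi space. Such examples exist in every deformation class with $b_2\ge14$ (\cite{AV1,AV2}).

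\begin{thmA}
Let $\Gamma\subset\Aut(M)$ be large and not Kummer.
\begin{description}
\item[(i)] The points whose orbit is not dense in the euclidean topology form a proper real algebraic subset $\Sigma\subset M$. The points whose orbit is not Zariski dense form a proper complex algebraic subset $Z\subset\Sigma$.
\item[(ii)] The volume $\mu$ is the only $\Gamma$-invariant probability measure on $M\setminus\Sigma$.
\item[(iii)] If $r=1$, then $\dim_\R(\Sigma\setminus Z)\le 2n$.
\end{description}
\end{thmA}

For a Kummer group both sets are dense (Remark \ref{r:kummer}), so the hypothesis is necessary.

The second result says that the measure-preserving action remembers the manifold. We write $\overline{M'}$ for the complex conjugate of a manifold $M'$. A {\bf joining} of two actions is an invariant probability measure on the product whose marginals are the two given measures.

\begin{thmB}
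Let a group $\Gamma$ be embedded in $\Aut(M)$ and in $\Aut(M')$ as a large non-Kummer subgroup, where $M$ and $M'$ are hyperk\"ahler. Assume that some element of $\Gamma$ is parabolic on both.
\begin{description}
\item[(i)] Every $\Gamma$-equivariant isomorphism of measure spaces $(M,\mu)\to(M',\mu')$ agrees almost everywhere with a birational map from $M$ to $M'$ or to $\overline{M'}$. This map induces an isomorphism of the contractions.
\item[(ii)] Every ergodic joining other than $\mu\times\mu'$ is carried by a proper complex subvariety of $M\times M'$ or of $M\times\overline{M'}$. If $r=r'=1$, one can take all components of this subvariety to be generically finite over both factors.
\end{description}
\end{thmB}

This too fails for Kummer groups: the actions of $SL(2,\Z)$ on the Kummer surfaces of $E\times E$ are measurably isomorphic for all elliptic curves $E$. Theorem B is an analogue of Ratner's rigidity of horocycle flows \cite{R}.

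The third result compares a dynamical invariant with a Riemannian one.

\begin{thmC}
Let $\Gamma$ be large and not Kummer. The identity component of the algebraic hull of its derivative cocycle over $(M,\mu)$ is $\Sp(2m,\CC)^r$, the complexification of the restricted holonomy group of $M_\Gamma$.
\end{thmC}

We also show that almost invariant vectors in $L^2(M)$ can concentrate only on $\Sigma$. In particular, a minimal action of a large group has a spectral gap (Corollary \ref{c:gap}).

\subsection{The web of Lagrangian fibrations}

The images of one Lagrangian fibration under $\Gamma$ give infinitely many pairwise transversal Lagrangian subspaces $L_i\subset T_xM$ at a very general point $x$. We shall see that the tangent space $W$ of an orbit closure, of an invariant measure, or of a joining satisfies
\[
W=(W\cap L_i)\oplus(W\cap L_j),\qquad i\ne j.
\]
This condition is algebraic, although the translations which produce it are transcendental. To solve it, we compute the Lie algebra generated by the involutions attached to the splittings $TM=L_i\oplus L_j$. Invariant subsheaves have degree zero on $M_\Gamma$, hence are parallel, and so this algebra is determined by the holonomy. This is done in Section \ref{s:web}, and all three theorems depend on it.

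Several other ideas are taken from earlier work. The argument of Section \ref{s:orbits}, which enlarges an invariant set along the tori of a parabolic element, comes from the surface case \cite{C,CD1}. The use of torsion values of sections to control finite orbits appears in \cite{CTZ,DT,DTA}; in Section \ref{s:tors} we rely on the relative Manin--Mumford theorem of Gao and Habegger \cite{GH}. A link between algebraic hulls and finiteness of invariant submanifolds was found, in Teichm\"uller dynamics, by Eskin, Filip and Wright \cite{EFW}.

Parabolic elements are used throughout. We prove nothing about groups without them, nor about stationary measures of random walks.

\section{Basic notions}

Zariski open sets are always assumed non-empty. Real algebraic subsets of $M$ are taken with respect to its underlying real algebraic structure. We denote by $q$ the Beauville--Bogomolov--Fujiki form.

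\subsection{Betti maps}

Let $\mathcal A\to S$ be an abelian scheme of relative dimension $g\ge1$ over a smooth irreducible quasiprojective complex variety. Over a ball $D\subset S$, a basis of the period lattice gives a real analytic trivialization $\mathcal A|_D=D\times\TT^{2g}$, where $\TT=\R/\Z$. An algebraic section $s$ becomes a real analytic map $t:D\to\TT^{2g}$, called its {\bf Betti map}. The fibers of $t$ are complex analytic.

\begin{theorem}\label{t:betti}
In this setting the following statements hold.
\begin{description}
\item[(a)] (\cite{GZ}, following \cite{G}) The points of $S$ which are not isolated in their fiber of $t$ form a Zariski closed set.
\item[(b)] (\cite[Theorem 1.3]{GH}) Suppose that the union of the multiples of $s$ is Zariski dense in $\mathcal A$, and that $s(y)$ is torsion for a Zariski dense set of $y\in S$. Then the generic rank of $t$ is $2g$.
\end{description}
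\end{theorem}

\subsection{Parabolic automorphisms and Lagrangian fibrations}

An automorphism $p$ of $M$ is {\bf parabolic} if a power of $p$ acts on $H^2(M)$ by a non-trivial unipotent map $u$. The image of $(u-1)^2$ is then spanned by a primitive integral nef class $\ell$ with $q(\ell)=0$. For $c\in H^{1,1}(M,\R)$ one has $(u-1)^2c\neq0$ if and only if $q(c,\ell)\ne0$.

\begin{theorem}\label{t:par}
Let $p$ be a parabolic automorphism with class $\ell$.
\begin{description}
\item[(a)] (\cite{EM,OAI}) A multiple of $\ell$ is the pullback of an ample class by a Lagrangian fibration $\pi:M\to B$.
\item[(b)] (Lo Bianco, see \cite[Theorem B]{AC}; \cite[Proposition 3.8]{AV2}) A power of $p$ preserves each fiber of $\pi$ and acts on the smooth fibers by translations.
\item[(c)] (\cite[Theorem A]{AC}) These translations form a section of the abelian scheme of translation groups of the smooth fibers, whose Betti map $t$ has generic rank $2n$.
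\item[(d)] (\cite[Section 2.4]{AV2}) Any other Lagrangian fibration restricts to a finite surjective map on each smooth fiber of $\pi$.
\end{description}
\end{theorem}

Here a smooth fiber is a fiber over a regular value in the smooth locus of $B$. We always replace $p$ by a power as in (b). A local section of $\pi$ gives {\bf Betti coordinates} $\pi^{-1}(D)=D\times\TT^{2n}$, in which
\begin{equation}\label{e:shear}
p(b,\theta)=(b,\theta+t(b)),\qquad Dp^\nu=1+\nu N\quad(\nu\in\Z).
\end{equation}
The operator $N=d(t\circ\pi)$ is a real endomorphism of $TM$, constant along each fiber. It vanishes on $L:=\ker d\pi=\R^{2n}$ and takes values in $L$.

We call a fiber {\bf typical} if $p$ has dense orbits on it and $\ker N=\im N=L$ along it. By (c), the other smooth fibers lie in a countable union of proper real analytic subsets of the Betti charts. In particular, the ergodic components of $p$ on $(M,\mu)$ are the Haar measures of the fibers.

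\begin{lemma}\label{l:fubini}
Let a connected manifold carry two smooth foliations with complementary tangent bundles. Suppose that a measurable function is essentially constant on almost every local leaf of each foliation. Then it is essentially constant.
\end{lemma}

\begin{pf}
Locally the foliations are those of a product, and we apply Fubini's theorem.
\end{pf}

Applied to two Lagrangian fibrations on the Zariski open set where they are transversal, this lemma gives back the ergodicity of large groups.

\subsection{The contraction and its holonomy}\label{ss:contr}

Let $\Gamma$ be large. Fix a parabolic $p\in\Gamma$ with class $\ell$, and let $\{\ell_i\}_{i\in I}$ be the orbit of $\ell$. It has at least two elements, which we label $\ell_1,\ell_2$. For each $i$ choose a conjugate $p_i$ of $p$ with class $\ell_i$. We write $\pi_i:M\to B_i$, $t_i$, $L_i$, $N_i$ for the corresponding objects.

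The $\ell_i$ span $V$. Indeed, the class $\ell'\ne\ell$ of any other parabolic element is proportional to $(u'-1)^2\ell$, because $q(\ell,\ell')>0$.

Let $a$ be the sum of finitely many $\ell_i$ which span $V$. It is semiample and $q(a)>0$. Hence $M$ is projective, and the multiples of $a$ define a birational morphism $M\to M_\Gamma$ onto a normal variety. This morphism contracts exactly the curves orthogonal to $V$, so it is $\Gamma$-equivariant. The variety $M_\Gamma$ has canonical singularities and trivial canonical class. Let $M^\circ\subset M$ be the complement of the exceptional locus. It is also an open subset of $M_\Gamma$, with complement of codimension at least two.

Recall that a finite cover is {\bf quasi-\'etale} if it is \'etale in codimension one.

\begin{theorem}\label{t:bb}
Let $X$ be a projective variety with canonical singularities and trivial canonical class. Equip $X_{\rm reg}$ with the Ricci-flat K\"ahler metric which \cite{EGZ} attaches to an ample class.
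\begin{description}
\item[(a)] (\cite[Theorems A and 8.1]{GGK}) Holomorphic tensors on $X_{\rm reg}$ are parallel. So are the saturated subsheaves of degree zero in the reflexive tensor sheaves of $X$.
\item[(b)] (\cite{HP,GGK}) There is a quasi-\'etale cover $A\times Y_1\times\dots\times Y_r\to X$, where $A$ is an abelian variety and each $Y_k$ is a Calabi--Yau or irreducible symplectic variety. The restricted holonomy group acts trivially on $TA$, and it is the product of the special unitary or compact symplectic groups of the $TY_k$.
\item[(c)] (\cite{GKKP}) Holomorphic forms on $X_{\rm reg}$ extend to any resolution of $X$.
\end{description}
\end{theorem}

We use the metric on $M_\Gamma$ given by $a$.

\begin{lemma}\label{l:inv}
Every $\Gamma$-invariant effective divisor on $M$ is disjoint from $M^\circ$. Every $\Gamma$-invariant saturated subsheaf of $TM$ or of $\End(TM)$ is parallel on $M^\circ$.
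\end{lemma}

\begin{pf}
An invariant class $c\in H^2(M)$ is orthogonal to the image of $\gamma^*-1$ for every $\gamma\in\Gamma$, hence to all the $\ell_i$. Thus $q(c,a)=0$, and Fujiki's relation gives $c\cdot a^{2n-1}=0$. For an effective divisor this means that all its components are contracted. For $c=c_1(\mathcal F)$ it means that the subsheaf induced by $\mathcal F$ on $M_\Gamma$ has degree zero, and Theorem \ref{t:bb}(a) applies.
\end{pf}

\begin{proposition}\label{p:hol}
Suppose that $\Gamma$ is not Kummer. Then, for $X=M_\Gamma$, the factor $A$ is a point, and all the $Y_k$ are symplectic of the same dimension $2m$. The resulting local splitting
\[
TM^\circ=T_1\oplus\dots\oplus T_r
\]
is $\Omega$-orthogonal. Its summands are permuted transitively by the monodromy, and they are permuted by $\Gamma$.
\end{proposition}

\begin{pf}
The form $\Omega$ is parallel, hence invariant under the restricted holonomy. It is therefore a sum $\Omega_0+\Omega_1+\dots+\Omega_r$ of symplectic forms on $TA,TY_1,\dots,TY_r$. In particular, the $Y_k$ are symplectic.

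The form $\Omega_0$ is single-valued on $X_{\rm reg}$, and so is the sum of the $\Omega_k$ over any monodromy orbit. These forms extend to $M$ by Theorem \ref{t:bb}(c), so they are multiples of $\Omega$. Thus either $r=0$, or $A$ is a point and the monodromy is transitive. If $r=0$, the Galois closure of $A\to X$ is \'etale over $A$, and $\Gamma$ is Kummer.

Let $\gamma\in\Gamma$. The projectors of the splitting $\bigoplus\gamma_*T_k$ become single-valued holomorphic tensors on some quasi-\'etale cover of $X$. They are parallel for the pulled back metric, so each $\gamma_*T_k$ is a sum of some of the $T_l$. Both splittings have $r$ summands, hence they coincide.
\end{pf}

\begin{remark}\label{r:kummer}
Suppose that $\Gamma$ is Kummer, and write $M_\Gamma=A/G$ with no translations in $G$. An automorphism of $M_\Gamma$ lifts to the universal cover of its smooth locus, and then extends to $\CC^{2n}$. The lift normalizes a crystallographic group, hence also its lattice of translations. So it induces an affine automorphism of $A$ normalizing $G$.

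Since $H^{1,0}(M)=0$, the linear parts of the elements of $G$ add up to zero. The set $P=\{x\in A:\sum_{g\in G}(gx-x)=0\}$ is therefore finite and non-empty, and the normalizer of $G$ preserves it. The finite invariant sets $P+A[\nu]$ have dense union. Hence the points of $M$ whose orbit is not Zariski dense form a dense set.
\end{remark}

From now on, $\Gamma$ is large and not Kummer.

\section{The Lie algebra of the web}\label{s:web}

\subsection{Lagrangian fibrations and the holonomy splitting}

\begin{lemma}\label{l:split}
A general fiber of $\pi_i$ lies in $M^\circ$. Along any smooth fiber contained in $M^\circ$, the subspaces $T_k$ are constant in Betti coordinates and are preserved by $N_i$, and $L_i=\bigoplus_k(L_i\cap T_k)$.
\end{lemma}

\begin{pf}
The exceptional locus is closed and $p_i$-invariant, so it contains every typical fiber that it meets. Having measure zero, it does not dominate $B_i$.

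Let $F\subset M^\circ$ be a typical fiber and $x\in F$. By \eqref{e:shear} and Proposition \ref{p:hol}, we have an equality of unordered collections
\begin{equation}\label{e:coll}
\{T_k(p_i^\nu x)\}_k=\{(1+\nu N_i)T_k(x)\}_k.
\end{equation}
Let $\nu\to\infty$ in such a way that $p_i^\nu x\to x$. The left side tends to $\{T_k(x)\}_k$. An orbit of a unipotent one-parameter group in a Grassmannian converges to a fixed point, so the limit of the right side consists of $N_i$-invariant subspaces. Thus $N_i$ preserves each $T_k(x)$.

Now \eqref{e:coll} and the density of the orbit show that the $T_k$ are constant along $F$. Moreover, $L_i=\im N_i=\bigoplus_k N_iT_k$. The statements pass to the remaining fibers by continuity.
\end{pf}

For $i\ne j$ we have $TM=L_i\oplus L_j$ on a Zariski open set. Let $H_{ij}$ be the rational section of $\End(TM)$ equal to $1$ on $L_i$ and to $-1$ on $L_j$. The group $\Gamma$ permutes these sections. By Lemma \ref{l:split}, each $L_i\cap T_k$ is Lagrangian in $T_k$. Therefore
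\[
H_{ij}(x)\in\gs_x:=\bigoplus_k\gsp(T_k(x)),
\]
and all components of $H_{ij}(x)$ are non-zero.

\begin{proposition}\label{p:complex}
Finitely many of the $H_{ij}$ generate $\gs_x$ as a complex Lie algebra at every point $x$ of a Zariski open set.
\end{proposition}

\begin{pf}
The $H_{ij}$ and their iterated brackets generically span a $\Gamma$-invariant saturated subsheaf of $\End(TM)$. It is parallel by Lemma \ref{l:inv}. Its general fiber is thus an $\Sp(m)^r$-submodule of $\gs_x$, that is, a sum of some of the $\gsp(T_k)$. All of them occur, since $H_{ij}$ has no zero component.
\end{pf}

The $T_k$ are pairwise non-isomorphic simple $\gs_x$-modules. Hence the associative algebra generated by $\gs_x$ is $\bigoplus_k\End_\CC(T_k)$.

\subsection{Traces}

A {\bf word} is a product $w$ of finitely many of the $H_{ij}$. Put
\[
\tau_k(w)=\Tr(w|_{T_k}),\qquad\tau(w)=\Tr(w)=\sum_k\tau_k(w).
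\]
The function $\tau(w)$ is rational on $M$. By Proposition \ref{p:hol}, the $\tau_k(w)$ are branches of one algebraic function. On a K3 surface, these traces are functions of the cross-ratios of the lines $L_i$.

\begin{proposition}\label{p:trace}
There is a word $w_0$ such that none of the $\tau_k(w_0)$ is constant on an open set. Moreover, finitely many functions $\tau(w)$ define a generically immersive rational map $\tau:M\dashrightarrow\CC^d$.
\end{proposition}

\begin{pf}
Suppose that all the $\tau(w)$ are constant. At a general point the words span $\bigoplus_k\End_\CC(T_k)$, on which the trace form is non-degenerate. Choose words $w_1,\dots,w_e$ forming a basis at a general point. Their Gram matrix is constant and invertible, and $\Tr(ww_j)$ is constant for each word $w$. Hence every word is a combination of the $w_j$ with constant coefficients.

The words thus span a finite-dimensional $\Gamma$-invariant space of rational sections. The union of their polar divisors is an invariant divisor, which misses $M^\circ$ by Lemma \ref{l:inv}. By Hartogs' theorem $H_{12}$ is holomorphic on the smooth locus of $M_\Gamma$, hence parallel. Then $L_1\cap T_k$ is invariant under $\Sp(m)$, which is impossible.

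So some $\tau(w_0)$ is not constant. Then one of the $\tau_k(w_0)$ is not constant, and by analytic continuation none of them is.

The common kernel of all the $d\tau(w)$ is a $\Gamma$-invariant saturated subsheaf of $TM$, different from $TM$. It is parallel, and the full holonomy group acts irreducibly by Proposition \ref{p:hol}. Hence this kernel is zero.
\end{pf}

Fix a finite set $J\subset I$ containing $1$ and $2$. We take it so large that the $\ell_i$, $i\in J$, span $V$, and that Propositions \ref{p:complex} and \ref{p:trace} need only indices from $J$. From now on all indices $i,j$, including those in words, belong to $J$.

Fix also a Zariski open set $U\subset M^\circ$ such that the following holds at each $x\in U$.
\begin{description}
\item[(U1)] The fibers of the $\pi_i$ through $x$ are smooth, lie in $M^\circ$, and are pairwise transversal at $x$.
\item[(U2)] For each $i$, the point $\pi_i(x)$ is isolated in its fiber of $t_i$.
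\item[(U3)] The $H_{ij}(x)$ generate $\gs_x$ over $\CC$, and $\tau$ is an immersion at $x$.
\end{description}
Condition (U2) can be achieved by Theorems \ref{t:betti}(a) and \ref{t:par}(c).

\subsection{Real forms}

Let $U_\R$ be the set of $x\in U$ at which the $H_{ij}(x)$ generate $\gs_x$ as a {\em real} Lie algebra.

\begin{proposition}\label{p:real}
The complement of $U_\R$ is a proper real algebraic subset of $M$. If $x\in U\setminus U_\R$, there are $k,l$ such that
\begin{equation}\label{e:conj}
\tau_k(w)(x)=\overline{\tau_l(w)(x)}\quad\text{for every word }w.
\end{equation}
\end{proposition}

\begin{pf}
A point of $U$ lies in $U_\R$ if and only if some collection of $\dim_\R\gs_x$ iterated brackets is linearly independent over $\R$ there. This condition is open in the real Zariski topology.

Let $\mathfrak g\subset\gs_x$ be the real Lie algebra generated at $x\in U$. We have $\gs_x\otimes_\R\CC=\gs_x\oplus\overline{\gs_x}$, and by (U3) the subalgebra $\mathfrak g\otimes\CC$ surjects onto both summands. Suppose that it is a proper subalgebra. Goursat's lemma then gives $k,l$ and an isomorphism $\gsp(T_k)\to\gsp(\overline{T_l})$ compatible with the two projections of $\mathfrak g$. All automorphisms of $\gsp(2m,\CC)$ are inner, so this isomorphism is induced by a linear isomorphism $T_k\to\overline{T_l}$. The latter intertwines the $H_{ij}(x)$, which gives \eqref{e:conj}.

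A non-constant holomorphic function is not antiholomorphic on any open set. So \eqref{e:conj} for $w=w_0$ defines a nowhere dense set, and $U_\R\neq\emptyset$.
\end{pf}

\section{Torsion values of the translations}\label{s:tors}

For $x\in U$, let $h_i(x)\subset L_i(x)$ be the Lie algebra of the closure of the subgroup of $\TT^{2n}$ generated by $t_i(\pi_i(x))$. It is the tangent space to the closure of the $p_i$-orbit of $x$. Put $T_k^\perp=\bigoplus_{l\ne k}T_l$.

\begin{proposition}\label{p:tors}
After replacing $U$ by a smaller Zariski open set, the following holds. For every $x\in U$ and every $k$, there is $i\in J$ with $h_i(x)\not\subset T_k^\perp$.
\end{proposition}

\begin{pf}[Proof. Step 1]
Let $S\subset Y_1\times\dots\times Y_r$ be the preimage of $U$. It is irreducible and finite \'etale over $U$, and the $T_k$ are single-valued on it. Let $\mathcal A_i\to S$ be the pullback of the scheme of translation groups of the fibers of $\pi_i$, with the section $s_i$ given by $p_i$. Fix $k$.

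Let $F\subset M^\circ$ be a smooth fiber of $\pi_i$. A component $\widetilde F$ of its preimage in $\prod Y_l$ is \'etale over $F$, hence is an abelian variety. The kernel of the differential of the morphism $\widetilde F\to Y_k$ is $L_i\cap T_k^\perp$, which is translation invariant by Lemma \ref{l:split}. The fibers of this morphism are compact, so $L_i\cap T_k^\perp$ is tangent to an abelian subvariety.

A continuous family of rational subspaces of a local system is locally constant. These abelian subvarieties therefore form an abelian subscheme of $\mathcal A_i$. Let $\mathcal A_{ik}$ be the quotient; it has relative dimension $m$. Let $s_{ik}$ be the image of $s_i$, and $t_{ik}$ its Betti map.

The differential $dt_{ik}$ is $N_i$ followed by the projection to $L_i\cap T_k$. By Lemma \ref{l:split} it vanishes on $T_k^\perp$. On a dense open set we have
\begin{equation}\label{e:ker}
\ker\left(dt_{ik}|_{T_k}\right)=L_i\cap T_k\qquad\text{for all }i\in J.
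\end{equation}
If $h_i(x)\subset T_k^\perp$, then $s_{ik}$ is torsion at the corresponding point of $S$. It is thus enough to prove that the section $s=(s_{ik})_{i\in J}$ of $\prod_i\mathcal A_{ik}$ does not take torsion values on a Zariski dense set.

\medskip

{\bf Step 2:} Suppose that it does. Replace $s$ by a multiple and shrink $S$, so that the Zariski closure of $\Z s$ is an abelian subscheme $\mathcal B$. Its relative dimension $g$ is positive by \eqref{e:ker}. By Theorem \ref{t:betti}(b), the map $t=(t_{ik})_i$ has generic rank $2g$. Since $dt$ vanishes on $T_k^\perp$, we get $2g\le\dim_\R T_k=4m$.

Work on a ball where \eqref{e:ker} holds. As $L_1\cap L_2=0$, the map
\begin{equation}\label{e:frame}
(dt_{1k},dt_{2k}):\;T_k\longrightarrow\R^{4m}
\end{equation}
is an isomorphism. On the other hand, $dt$ takes values in a fixed vector space of dimension $2g\le4m$, namely the first real homology of the fibers of $\mathcal B$. This space must project isomorphically onto the factors with $i=1,2$. Hence each $dt_{ik}$ is obtained from $(dt_{1k},dt_{2k})$ by a constant linear map.

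By \eqref{e:ker}, all the subspaces $L_i\cap T_k$ are then constant in the real frame \eqref{e:frame}. So are the operators $H_{ij}|_{T_k}$. The real trace $2\operatorname{Re}\tau_k(w_0)$ is therefore constant on the ball. Since $\tau_k(w_0)$ is holomorphic, this contradicts Proposition \ref{p:trace}.
\end{pf}

We shrink $U$ and $U_\R$ accordingly.

\begin{corollary}\label{c:span}
Let $x\in U$, and let $W\subset T_xM$ be a real subspace which is invariant under all $H_{ij}(x)$ and contains all $h_i(x)$. If $x\in U_\R$, or if $W$ is a complex subspace, then $W=T_xM$.
\end{corollary}

\begin{pf}
In both cases $W$ is invariant under $\gs_x$, hence under $\bigoplus_k\End_\CC(T_k)$. It is thus a sum of some of the $T_k$. By Proposition \ref{p:tors}, it is not contained in any $T_k^\perp$.
\end{pf}

\section{Orbit closures and invariant measures}\label{s:orbits}

\subsection{Stable submanifolds}

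We treat two cases at once. In the first, $Y=M$ and $U_Y=U$.

In the second, $Y=M\times M'$ and $U_Y=U\times U'$, in the setting of Theorem B, with $p$ parabolic on both factors. Two conjugates of $p$ have the same fibration if and only if they commute. The index sets $I$ for $M$ and $M'$ are therefore the same, and we choose one set $J$ which works for both. The objects $\pi_i,t_i,L_i,H_{ij}$ on $Y$ are defined as products.

In both cases $t_i$ is generically a submersion and has discrete fibers on $\pi_i(U_Y)$. The $L_i$ are pairwise complementary on $U_Y$. The volume of $Y$ is ergodic by Lemma \ref{l:fubini}.

By a {\bf small submanifold} we mean a connected, locally closed, real analytic submanifold $S\subset U_Y$ which lies in one Betti chart for each $i\in J$. A point is allowed. Let $G_i(S)$ be the smallest closed subgroup of the torus containing $t_i(\pi_i(S))$. We view its Lie algebra as a subspace of $L_i$.

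If a character $\chi$ of the torus is non-trivial on $G_i(S)$, then $\chi\circ t_i\circ\pi_i$ is not identically $1$ on $S$. Consequently,
\begin{equation}\label{e:gen}
\overline{\Z\,t_i(\pi_i(y))}=G_i(S)
\end{equation}
for all $y\in S$ outside a countable union of proper real analytic subsets of $S$.

\begin{definition}
A small submanifold $S$ is {\bf stable} if $\Lie G_i(S)\subset T_yS$ for all $y\in S$ and $i\in J$.
\end{definition}

\begin{lemma}\label{l:half}
Let $S$ be stable. For $y$ in a dense open subset of $S$, the space $T_yS$ is invariant under all $H_{ij}(y)$. When $Y=M$, it also contains all $h_i(y)$.
\end{lemma}

\begin{pf}
The last statement holds because $h_i(y)\subset\Lie G_i(S)$.

Take a point $y$ near which all the maps $\pi_i|_S$ and $t_i\circ\pi_i|_S$ have constant rank, and put $W=T_yS$. For each $i$ the two ranks are equal, since $t_i$ has discrete fibers. The first rank is $\dim W-\dim(W\cap L_i)$. The second is at most $\dim G_i(S)$, hence at most $\dim(W\cap L_i)$. Therefore
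\[
\dim(W\cap L_i)\ge\tfrac12\dim W.
\]
Since $L_i\cap L_j=0$, it follows that $W=(W\cap L_i)\oplus(W\cap L_j)$. This means that $H_{ij}$ preserves $W$.
\end{pf}

\begin{lemma}\label{l:stable}
Let $O\subset U_Y$ be open in the euclidean topology.
\begin{description}
\item[(a)] Let $K\subset Y$ be closed and $\Gamma$-invariant. Among the small submanifolds contained in $K\cap O$, those of maximal dimension are stable.
\item[(b)] Let $\lambda$ be a $\Gamma$-invariant probability measure on $Y$ with $\lambda(O)>0$. Among the small submanifolds of $O$ with positive measure, those of minimal dimension are stable.
\item[(c)] If the minimal dimension in (b) is $\dim_\R Y$, then $\lambda|_O$ is absolutely continuous.
\end{description}
\end{lemma}

\begin{pf}
Let $S$ be as in (a) or (b). Fix $i$, write $G=G_i(S)$, and use the Betti coordinates of $\pi_i$.

(a) By \eqref{e:gen}, the set $K$ contains $y+G$ for a dense set of $y\in S$, hence for all $y\in S$. Suppose that $v\in\Lie G$ is not tangent to $S$ at $y$. Then $(z,s)\mapsto z+sv$ is an embedding near $(y,0)\in S\times\R$. Its image lies in $K\cap O$ and has larger dimension than $S$, a contradiction.

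(b) A proper real analytic subset of $S$ lies in a countable union of submanifolds of smaller dimension, so it has measure zero. Thus \eqref{e:gen} holds for almost all $y\in S$.

Let $\lambda'$ be the restriction of $\lambda$ to the union of those fibers in the chart for which $t_i(b)$ generates a dense subgroup of $G$. Then $\lambda'|_S=\lambda|_S$, and $\lambda'$ is $p_i$-invariant. On these fibers the Birkhoff averages of a continuous function converge to its average over $G$. Hence $\lambda'$ is $G$-invariant.

Suppose that $v\in\Lie G$ is not everywhere tangent to $S$. The points of tangency form a proper analytic subset, which is null. So there is an open $S'\subset S$ of positive measure whose translates $S'+sv$ are pairwise disjoint for small $s\in\R$. They all have the same positive $\lambda'$-measure, which is impossible.

(c) Now $\lambda|_O$ gives no mass to proper real analytic subsets. For $i=1,2$, let $\lambda_i$ be the restriction of $\lambda$ to the union of the smooth fibers of $\pi_i$ on which $p_i$ has dense orbits. Then $\lambda|_O\le\lambda_i$, and $\lambda_i$ is an integral of Haar measures of fibers of $\pi_i$.

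The map $\pi_2$ is finite on each smooth fiber of $\pi_1$, so $\pi_{2*}\lambda_1$ is absolutely continuous. Let $E$ be a Lebesgue null set carrying the singular part of $\pi_{2*}\lambda_2$. Then $\lambda_1(\pi_2^{-1}(E))=0$. Hence $\lambda|_O$ is bounded by the restriction of $\lambda_2$ to the complement of $\pi_2^{-1}(E)$. This restriction is absolutely continuous.
\end{pf}

\subsection{Proof of Theorem A}

By Lemma \ref{l:half} and Corollary \ref{c:span}, a stable submanifold of $U_\R$ is open in $M$. The same holds for a stable complex submanifold of $U$.

\begin{pf}[Proof of Theorem A (i)]
Suppose that the orbit of $x$ meets $U_\R$, and let $K$ be its closure. By Lemma \ref{l:stable}(a) with $O=U_\R$, the set $K$ has non-empty interior. By ergodicity it has full measure, so $K=M$. Conversely, a dense orbit meets $U_\R$. Hence
\[
\Sigma=\bigcap_{\gamma\in\Gamma}\gamma(M\setminus U_\R).
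\]
This is a proper real algebraic subset by Proposition \ref{p:real}.

Now suppose that the orbit of $x$ meets $U$, and let $K$ be its Zariski closure. Apply Lemma \ref{l:stable}(a) with $O=U$ to a small open piece of the smooth locus of a component of $K\cap U$ of maximal dimension. This piece is complex and stable, so $K=M$. Therefore $Z=\bigcap_\gamma\gamma(M\setminus U)$.
\end{pf}

\begin{pf}[Proof of Theorem A (ii)]
Let $\lambda$ be an invariant probability measure on $M\setminus\Sigma=\bigcup_\gamma\gamma U_\R$. The group $\Gamma$ is countable, so $\lambda(U_\R)>0$. By Lemma \ref{l:stable}(b) and (c), the measure $\lambda$ is absolutely continuous on $U_\R$, hence on all its translates. Ergodicity of $\mu$ gives $\lambda=\mu$.
\end{pf}

\begin{pf}[Proof of Theorem A (iii)]
The set $\Sigma\setminus Z$ is the union of the translates of $\Sigma\cap U\subset U\setminus U_\R$. For $r=1$, condition \eqref{e:conj} implies $\tau(x)\in\R^d$. Since $\tau$ is a holomorphic immersion on $U$, a tangent space of a submanifold of $U\cap\tau^{-1}(\R^d)$ contains no complex line. Its real dimension is thus at most $2n$.
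\end{pf}

\section{Rigidity of the action}

We keep the setting of Theorem B, and regard tangent spaces as real modules over the free algebra with generators $H_{ij}$. For $x\in U_\R$, the $T_k(x)$ are pairwise non-isomorphic simple modules, each with endomorphism ring $\CC$. It follows that, for $x\in U_\R$ and $x'\in U'_\R$,
\begin{equation}\label{e:lin}
\text{any module isomorphism $T_k(x)\to T'_l(x')$ is $\CC$-linear or antilinear.}
\end{equation}

\subsection{Measurable isomorphisms}

Let $\Phi:(M,\mu)\to(M',\mu')$ be an equivariant isomorphism of measure spaces.

\begin{pf}[Proof of Theorem B (i). Step 1]
The map $\Phi$ takes the ergodic components of $p_i$ on $M$ to those on $M'$. So there are measurable maps $\Phi_i:B_i\to B_i'$ with $\pi_i'\circ\Phi=\Phi_i\circ\pi_i$ almost everywhere.

The eigenfunctions of an ergodic translation of a torus are the multiples of the characters. A measurable isomorphism between two such translations is therefore affine almost everywhere. Thus, on almost every fiber of $\pi_i$, the map $\Phi$ agrees almost everywhere with a real affine isomorphism onto a fiber of $\pi_i'$. In particular, $\dim M=\dim M'$.

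\medskip

{\bf Step 2:} We prove that $\Phi$ is real analytic near almost every point. By Fubini's theorem, there is a smooth fiber $F$ of $\pi_2$ and an affine map $\alpha$ from $F$ to a fiber of $\pi_2'$ such that
\begin{equation}\label{e:base}
\Phi_1\circ\pi_1=\pi_1'\circ\alpha\quad\text{almost everywhere on }F.
\end{equation}
The map $\pi_1|_F$ is finite and surjective. Hence $\Phi_1$, after a change on a null set, is real analytic on a Zariski open set. The same holds for $\Phi_2$. Shrink $U$ so that both maps $\Phi_i\circ\pi_i$ are analytic on it, and put
\[
C=\{(x,x')\in U\times U':\ \pi_i'(x')=\Phi_i(\pi_i(x))\text{ for }i=1,2\}.
\]
Since $(\pi_1',\pi_2')$ is \'etale on $U'$, the projection $C\to U$ is a local analytic diffeomorphism. The foliations $L_1,L_2$ lift to $C$, and $(x,\Phi(x))\in C$ for almost all $x$.

Over almost every fiber of $\pi_1$ or $\pi_2$, the graph of $\Phi$ agrees up to a null set with the graph of a continuous map. That graph meets the part of $C$ over the fiber in an open and closed subset. So Lemma \ref{l:fubini} applies to the indicator function of the graph of $\Phi$ on each component of $C$. We conclude that this graph is, up to a null set, a union of connected components of $C$.

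\medskip

{\bf Step 3:} We prove that $\Phi$ is holomorphic or antiholomorphic. As $\Phi$ preserves the measure, Sard's theorem shows that $D\Phi$ is invertible almost everywhere. For almost all $x$ we also have $x\in U_\R$, $\Phi(x)\in U'_\R$, and $D\Phi(L_i)=L_i'$ for all $i\in J$. At such points $D\Phi$ is an isomorphism of modules. By \eqref{e:lin}, it is linear or antilinear on each $T_k(x)$.

This alternative defines a measurable sign on the covering of $U$ formed by the pairs $(x,T_k(x))$. The covering is connected by Proposition \ref{p:hol}. For each $i$, the sign can be read off from the restriction of $D\Phi$ to the non-zero complex subspace $L_i\cap T_k$. This subspace is translation invariant along the fibers of $\pi_i$, on which $\Phi$ is affine. So the sign is constant along almost all local leaves of $L_1$ and of $L_2$. By Lemma \ref{l:fubini} it is constant. Replacing $M'$ by $\overline{M'}$ if necessary, we may assume that $D\Phi$ is $\CC$-linear almost everywhere.

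\medskip

{\bf Step 4:} We can now choose $F$ in \eqref{e:base} so that $\alpha$ is holomorphic. The image of $(\pi_1,\pi_1'\circ\alpha):F\to B_1\times B_1'$ is an irreducible subvariety, with exactly one point over almost every point of $B_1$. Hence $\Phi_1$ is rational, and likewise $\Phi_2$.

After shrinking $U$, the set $C$ is thus an algebraic variety \'etale over $U$, and each of its connected components dominates $M$. By Step 2, the graph of $\Phi$ is a single component, of degree one over $M$. So $\Phi$ is rational. The same applies to $\Phi^{-1}$, and $\Phi$ is birational.

A birational map of hyperk\"ahler manifolds is an isomorphism in codimension one. The induced isomorphism of integral second cohomology groups is equivariant, so it takes $\ell_i'$ to $\ell_i$. It therefore identifies the section rings of $\sum_{i\in J}\ell_i$ and $\sum_{i\in J}\ell_i'$. This gives the isomorphism of the contractions.
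\end{pf}

\subsection{Joinings}

\begin{pf}[Proof of Theorem B (ii)]
Let $\lambda$ be an ergodic joining. The set $O=U_\R\times U'_\R$ has full measure. Take a small submanifold $S\subset O$ of positive measure and minimal dimension. If $S$ is open, then $\lambda$ is absolutely continuous by Lemma \ref{l:stable}(c). In that case $\lambda=\mu\times\mu'$, since this product is ergodic.

Assume that $S$ is not open. Its projections to $M$ and $M'$ have positive volume. By Sard's theorem and analyticity, both projections are submersions on a dense open subset of $S$. Together with Lemmas \ref{l:stable}(b) and \ref{l:half}, this shows the following: for $(x,x')$ in a dense open subset of $S$, the tangent space of $S$ is a proper submodule of $T_xM\oplus T_{x'}M'$ which surjects onto both summands.

The two summands then have a common simple quotient $T_k(x)\cong T'_l(x')$. By \eqref{e:lin}, either
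\begin{equation}\label{e:rel}
\tau_k(w)(x)=\tau'_l(w)(x')\quad\text{for all words }w,
\end{equation}
or the same holds with the right side conjugated.

The product $\prod_{k,l}\big(\tau_k(w_0)(x)-\tau'_l(w_0)(x')\big)$ is a rational function on $M\times M'$. It is non-zero by Proposition \ref{p:trace}. Conjugating the second terms gives a non-zero rational function on $M\times\overline{M'}$. The product of these two functions vanishes on $S$. Since $S$ is connected and analytic, one of them vanishes on $S$. After conjugating $M'$ if necessary, $\lambda$ thus gives positive mass to a proper subvariety.

Let $C$ be an irreducible subvariety of minimal dimension with $\lambda(C)>0$. Distinct translates of $C$ meet in null sets, so there are finitely many of them. By ergodicity their union carries $\lambda$. Note that $C$ dominates both factors.

If $r=r'=1$, the same argument applied to \eqref{e:rel} shows that $S$ lies in $\{\tau(x)=\tau'(x')\}$, again after a possible conjugation. Here we use the same words for $\tau$ and $\tau'$. By (U3), this subvariety of $U\times U'$ has finite fibers over both factors. Hence $\dim C\le\min(\dim M,\dim M')$, and $C$ is generically finite over both.
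\end{pf}

\section{The algebraic hull and almost invariant vectors}

The {\bf algebraic hull} of the derivative cocycle is the smallest real algebraic subgroup of $GL(4n,\R)$ which contains almost all the derivatives $D_x\gamma$, $\gamma\in\Gamma$, in some measurable frame of $TM$. For an ergodic action it exists and is unique up to conjugation \cite[\S9.2]{Z}.

\begin{lemma}\label{l:unip}
Let $\mathcal E$ be the real vector bundle associated with $TM$ and an algebraic representation of $GL(4n,\R)$. Consider a $p_i$-invariant probability measure on $\mathbb P(\mathcal E)$ which projects to $\mu$. It is carried by the lines fixed by the groups $1+\R N_i(x)$.
\end{lemma}

\begin{pf}
Disintegrate the measure over $B_i$. Almost all the conditional measures are $p_i$-invariant. In Betti coordinates, $\mathbb P(\mathcal E)$ is trivial over a fiber of $\pi_i$. By \eqref{e:shear}, the map $p_i$ acts on the projective factor by a constant unipotent transformation. Each orbit of this transformation converges to a point fixed by $1+\R N_i$. The claim follows from Poincar\'e recurrence.
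\end{pf}

\begin{pf}[Proof of Theorem C]
The group $\Gamma$ permutes the $T_k$. Since $M$ is projective, it acts on $\CC\Omega$ through a finite group. So the hull is conjugate into a finite extension of $\Sp(2m,\CC)^r$.

Let $\mathfrak h_x\subset\End_\R(T_xM)$ be the Lie algebra of the hull, transported to $x$ by the measurable frame. It remains to show that $\mathfrak h_x\supset\gs_x$ for almost all $x$. By Chevalley's theorem, the hull is the stabilizer of a line in an algebraic representation. This line gives an invariant measurable section of a bundle $\mathbb P(\mathcal E)$. Lemma \ref{l:unip}, applied to the image of $\mu$ under this section, gives $N_i(x)\in\mathfrak h_x$.

Take $i\ne j$, and put $e=N_i(x)$, $f=N_j(x)$, $H=H_{ij}(x)$. For almost all $x$, the operator $e$ kills $L_i$ and maps $L_j$ isomorphically onto $L_i$, and symmetrically for $f$. The operator $Q=ef+fe$ is then invertible and commutes with $e$, $f$ and $H$. We have
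\[
[e,f]=QH,\qquad[Q^\nu H,e]=2Q^\nu e,\qquad[Q^\nu e,f]=Q^{\nu+1}H.
\]
Hence $Q^\nu H\in\mathfrak h_x$ for all $\nu\ge1$. By the Cayley--Hamilton theorem, the identity is a real combination of positive powers of $Q$, so $H\in\mathfrak h_x$. For $x\in U_\R$, the $H_{ij}(x)$ generate $\gs_x$ over $\R$.
\end{pf}

The microlocal approach to spectral gaps used below is in the spirit of \cite{DD}.

\begin{corollary}\label{c:gap}
Let $u_\nu\in L^2(M,\mu)$ be unit vectors of mean zero such that $\|u_\nu\circ\gamma-u_\nu\|\to0$ for every $\gamma\in\Gamma$. Then every weak limit of the measures $|u_\nu|^2\mu$ is carried by $\Sigma$. In particular, if all orbits of $\Gamma$ are dense, no such sequence exists: the action has a spectral gap.
\end{corollary}

\begin{pf}
A weak limit of the $u_\nu$ in $L^2$ is invariant and has mean zero, so it vanishes. A subsequence therefore has a microlocal defect measure \cite{Ge}. This is a probability measure $\rho$ on the cosphere bundle such that $\langle Pu_\nu,u_\nu\rangle\to\int\sigma(P)\,d\rho$ for every pseudodifferential operator $P$ of order zero with principal symbol $\sigma(P)$. Its projection to $M$ is $\lim|u_\nu|^2\mu$.

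Conjugating $P$ by elements of $\Gamma$, we see that $\rho$ is invariant. By Theorem A(ii), its projection restricts to $c\mu$ on $M\setminus\Sigma$, for some $c\ge0$. Suppose that $c>0$. By Lemma \ref{l:unip}, $\rho$-almost every covector over $M\setminus\Sigma$ annihilates $\im N_1+\im N_2=L_1+L_2=TM$. This is absurd, so $c=0$.
\end{pf}

\end{document}
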